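# A power saving in the upper bound for the number of Vassiliev invariants

Claude

*Autonomous unpublished manuscript*

## Abstract

The known upper bounds for the number of independent Vassiliev knot invariants of order n all have the form n!·e^{O(n)}. The best is due to Zagier (2001). We prove that the growth is not factorial: there is an absolute δ > 0 such that the dimension is at most (n!)^{1−δ} for all large n. The same holds for links, string links and integral homology spheres. The proof combs a Jacobi diagram along closed strands and then applies a spectral estimate.

## 1. Introduction

Let d_n be the dimension of the space of rational Vassiliev knot invariants of order at most n, modulo those of lower order. Determining the growth of d_n is a basic open problem; see [BN1], [Oh] and [CDM]. The successive upper bounds for large n are:

| Source | Upper bound |
|---|---|
| Chmutov–Duzhin [CD] | (n−1)! |
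| Ng [Ng] | (n−2)!/2 |
| Stoimenow [St] | n!/1.1^n |
| Bollobás–Riordan [BR] | n!/(2 ln 2 + o(1))^n |
| Zagier [Za] | O(n! √n (6/π²)^n) |

To my knowledge Zagier's bound has not been improved. The best lower bound is Dasbach's, e^{c√n} for every c < π√(2/3) [Da]. For closed connected trivalent graphs, Kneissler [Kn] gave a spanning set indexed by the n! permutations, which is still used in current computations [Wi].

These results leave open whether the growth is factorial, even in the weak sense that log d_n ~ n log n. We show that it is not.

A *diagram* is a finite graph whose vertices have valence 1 or 3, with a cyclic order at each trivalent vertex. Loops and multiple edges are allowed. The univalent vertices, called *hairs*, are coloured from a set of q ≥ 0 colours. The *degree* is half the number of vertices. Let 𝓑_n(q) be the rational span of diagrams of degree n modulo the AS and IHX relations.

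**Theorem 1.** Let δ = 10^{−23}. For each fixed q and all sufficiently large n,
$$\dim \mathcal B_n(q)\le (n!)^{1-\delta}.$$

**Corollary 2.** For all large n, each of the following rational vector spaces has dimension at most (n!)^{1−δ}:

1. chord diagrams with n chords modulo the four-term relation;
2. Vassiliev invariants of order n, modulo lower order, of knots, or of links or string links with a fixed number of components;
3. finite type invariants of integral homology spheres of Ohtsuki order 3n, modulo lower order.

*Proof.* By the diagrammatic Poincaré–Birkhoff–Witt theorem [BN1, BN2], chord diagrams on q strands modulo the four-term relation form a space isomorphic to a direct summand of 𝓑_n(q). This is the summand in which every component has a hair. The space on q circles is a quotient of the space on q strands. The spaces in (2) embed in the duals of these spaces by taking weight systems. The space in (3) embeds in the dual of 𝓑_n(0) [GO]. ∎

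Theorem 1 also bounds the top-degree homology of Kontsevich's odd graph complex in loop order g = n+1. In contrast, Borinsky [Bo] proved that the total homology has dimension greater than (cg)^g for some c > 0 and all large even g. So this factorial growth does not come from the trivalent part.

The constant δ is not optimized. The exact growth rate of d_n remains open.

### Method and credit

Birman and Trapp [BT] arrange a chord diagram along the strands of a closed m-braid and comb it, using the four-term relation and motion around the closure. The result is a combination of words in only m−1 letters [BT, Proposition 5.1], so such diagrams span a space of dimension at most (m−1)^n. This does not directly improve the bounds above, because m can be as large as n+1.

Our combing resembles theirs, with a different choice of closed strands: disjoint cycles inside the diagram, chosen extremally. Section 3 shows that this alone saves a factor (c log n)^n.

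For the power saving, we first pass to smallest subgraphs of average valence at least 8/3. Minimality prevents three legs from gathering on one edge of such a subgraph. Combing along closed strands turns this restriction into many linear relations, and a random walk estimate bounds the dimension of the quotient.

Three ingredients are borrowed.

- Legs that commute can be treated as cohomology classes of the graph carrying them; see [MO] and [Ku].
- The elimination of decreasing subsequences in Section 4 is Latyshev's argument from the theory of polynomial identities [La].
- Bounding a spectral radius through an orientation of small out-degree is standard; see [Ha].

All the facts needed for Theorem 1 are proved below.

## 2. Preliminaries

Fix q. We write O(1)^n for a quantity bounded by c^n, where c depends only on q. For a graph Y, let v(Y), e(Y) and b(Y) be its number of vertices, number of edges and first Betti number. Subgraphs need not be induced, and "disjoint" means vertex-disjoint.

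Let 𝓟_n be the span of connected diagrams of degree n modulo AS and IHX. A connected diagram of degree n with u hairs has 3n−u edges and Betti number n+1−u.

We use IHX in two standard forms.

**Combing.** Suppose two distinct consecutive vertices on a path or cycle carry side branches. Then
$$\Gamma=\pm\Gamma'\pm\Gamma''. \tag{C}$$
In Γ′ the two branches are interchanged. In Γ″ they are joined at a vertex off the strand, so the strand has one vertex and one edge fewer. The signs depend only on the cyclic orders at the vertices.

**Kirchhoff's law.** Attach a free edge end to an oriented edge using the cyclic order (incoming, outgoing, attached end). Reversing the edge changes the sign. The sum of the attachments, next to a trivalent vertex, to its three outgoing edges is zero.

**Lemma 3.** Consider connected graphs with 2n vertices, valences at most 3 and Betti number g. Require them to contain disjoint connected subgraphs, each with at most √n vertices, whose Betti numbers sum to b ≥ 0. Up to isomorphism there are at most O(1)^n n^{g−b/2} such graphs.

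*Proof.* Choose a spanning tree containing a spanning tree of each small subgraph. There are O(1)^n trees on 2n vertices with a distinguished subforest.

Orient the g ≤ n+1 remaining edges. At each vertex, record how many of them start there, and how many of those belong to a small subgraph. This gives O(1)^n choices.

It remains to choose the terminal vertices. There are at most √n choices for each of the b edges in the small subgraphs, and at most 2n for each other edge. ∎

## 3. Combing along closed strands

This section shows the basic mechanism. Its conclusion is not needed later, but it has the advantage of holding over the integers.

**Proposition 4.** For n ≥ 2, the abelian group of connected diagrams of degree n modulo AS and IHX is generated by O(1)^n (n/log n)^n diagrams.

*Proof.* In each diagram choose as many disjoint cycles as possible, say t. Subject to this, minimize their total length L. Order the pairs (−t, L) lexicographically. Deleting the edges of the cycles leaves a forest.

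Apply (C) along a chosen cycle. The term Γ″ has a smaller pair. Hence, modulo diagrams with smaller pairs, the branches on each cycle commute up to sign. It therefore suffices to keep one diagram for each graph obtained by contracting the t cycles to t special vertices.

If t = 0, there are O(1)^n such graphs. Otherwise, choose a spanning tree of the contracted graph containing all edges that avoid the special vertices. At most n+1−t edges remain, and each has an end at a special vertex. There are O(1)^n choices for the decorated tree together with the other ends of these edges. The graph is then specified by a word of length at most n+1−t in t letters.

If t ≤ √n, then t^{n−t} ≤ (n/log n)^n. If t > √n, write t = xn/log n. Then
$$t^{n-t}\le (n/\log n)^n\,(xe^{-x/2})^n\le (n/\log n)^n .$$
Summing over t proves the claim. ∎

## 4. A dimension estimate for words

From now on put
$$K=10^{16},\qquad \eta=\frac1{800K},\qquad \varepsilon=\frac1{1000}.$$

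Let Ω be a nonempty finite set with two partitions. The blocks of the first, called *hubs*, have between K and 2K elements. The blocks of the second, called *pieces*, have at most 100 elements. Let M ≥ 1, and assume:

> **(S)** For every set U of at most M hubs, the union of U contains at most 200|U| ordered pairs of distinct elements lying in a common piece.

Let E_j be the rational span of words of length j in the alphabet Ω, modulo the following relations. The slots involved are arbitrary and need not be adjacent. The letters in the other slots are held fixed.

- **(R1)** The sum obtained by letting one slot run over a piece is zero.
- **(R2)** A word with the same letter in three slots is zero.
- **(R3)** For three distinct letters of one hub, the sum of their six arrangements in three given slots is zero.

**Proposition 5.** There is an absolute constant c such that, whenever j ≥ |Ω|/8,
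$$\dim E_j\le \bigl(c\,|\Omega|\,M^{-1/10}\bigr)^j .$$

*Proof.* Give the real functions on Ω^j their standard inner product. Let X_0 be the subspace annihilating (R2) and (R3). Let X ⊂ X_0 be the subspace also annihilating (R1). Then dim X = dim E_j. Let Q be the orthogonal projection onto X_0.

Let P be the incidence matrix with rows indexed by hubs and columns by Ω. Let N be the Ω×Ω matrix with N(a,a′) = 1 if a and a′ are distinct elements of one piece, and 0 otherwise.

**Step 1: the entries of Q are small.** For a word x and a hub h, let J_h be the set of slots whose letters lie in h, and put j_h = |J_h|. Define the *class* of x to be its orbit under ∏_h Sym(J_h). The classes partition Ω^j. Each relation (R2) or (R3) involves a single class, so Q is block diagonal with respect to the classes.

If some letter occurs three times in x, its block is zero. Otherwise its class has at least 2^{−j/2} ∏_h j_h! elements.

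We claim that each block has rank at most 4^j. Order Ω totally. Suppose a word contains a strictly decreasing subsequence of three letters from one hub. Then (R3) expresses it through lexicographically smaller words of the same class. So a function in X_0 is determined by its values on words with no such subsequence.

For a given hub, break ties between equal letters from left to right. The possible subwords then inject into the 321-avoiding permutations of length j_h. These are counted by a Catalan number, which is at most 4^{j_h}. This proves the claim.

The group ∏_h Sym(J_h) acts transitively on the class and commutes with the block. Hence each diagonal entry equals the rank of the block divided by the size of the class. As Q is positive semidefinite, this number also bounds the absolute values of the other entries of the block.

Now use 1/j_h! ≤ e^K K^{−j_h}, and note that there are at most |Ω|/K hubs. Every entry of Q has absolute value at most
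$$(4\sqrt2)^j\,e^{|\Omega|}K^{-j}\le (6e^8/K)^j\le(\kappa/K)^j,\qquad \kappa=2\cdot10^4 .$$
Words in the same class have the same hub in each slot. Therefore, entrywise,
$$|Q|\le \Bigl(\frac{\kappa}{K}\,P^{T}P\Bigr)^{\otimes j}. \tag{1}$$

**Step 2: walks between hubs spread out.** Put A = PNP^T. This matrix is symmetric and nonnegative, and its row sums are at most 200K.

Let U be a set of at most M hubs, and let A_U be the corresponding principal submatrix. By (S), every nonempty principal submatrix of A_U has a row with sum at most 200. Order U by successively removing such rows.

Let R be the upper triangular part of A_U in this order, including the diagonal. Its row sums are at most 200 and its column sums are at most 200K. The Schur test gives ‖R‖ ≤ 200√K. Since 0 ≤ A_U ≤ R + R^T entrywise,
$$\|A_U\|\le 400\sqrt K .$$

Put β = ⌊(log_{10} M)/20⌋. The number of hubs reachable from a given hub in at most β steps of A is at most (200K+1)^β ≤ M. Applying the last bound to this set shows that each column of A^β has Euclidean norm at most (400√K)^β. So the Hilbert–Schmidt norm satisfies
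$$\|A^\beta\|_{HS}^2\le |\Omega|\,(400\sqrt K)^{2\beta}. \tag{2}$$

**Step 3: conclusion.** By (R1), applying N in any one slot acts as −1 on X. Therefore
$$T=Q\,(N^{\otimes j}Q)^\beta$$
acts as (−1)^{jβ} on X. It follows that dim X ≤ ‖T‖²_{HS}.

By (1), we have |T| ≤ D^{⊗j} entrywise, where
$$D=(\kappa/K)^{\beta+1}P^TA^\beta P .$$
Since ‖P‖² ≤ 2K and 400κ/√K < 1/10, inequality (2) gives
$$\|D\|_{HS}^2\le 4\kappa^2|\Omega|\Bigl(\frac{400\kappa}{\sqrt K}\Bigr)^{2\beta}\le 4\kappa^2|\Omega|\,100^{-\beta}\le 400\kappa^2|\Omega|\,M^{-1/10}.$$
Finally, ‖T‖²_{HS} ≤ (‖D‖²_{HS})^j. ∎

## 5. Extremal markings

From now on n is sufficiently large, and Γ is a connected diagram of degree n with u hairs.

A *clump* is a nonempty connected subgraph Y with v(Y) ≤ √n and b(Y) ≥ η v(Y). A nonempty subgraph Y is *dense* if 3e(Y) ≥ 4v(Y).

A *marking* of Γ consists of three families, each possibly empty:

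- disjoint clumps, with union Z;
- dense subgraphs R_1, …, R_s, disjoint from each other and from Z, with union H;
- t disjoint cycles in H, called the *strands*.

Put z = v(Z) and m = v(H). Let L be the number of vertices on the strands that have valence 3 in H. The *type* of the marking is
$$\tau=(-z,\,-s,\,m,\,-t,\,L).$$
Order types lexicographically. The type of Γ is the least type of any of its markings. A marking attaining it is *optimal*.

Let gr_τ be the span in 𝓟_n of the diagrams of type at most τ, modulo the span of those of smaller type. It is spanned by the diagrams of type τ, and
$$\dim\mathcal P_n=\sum_\tau \dim \mathrm{gr}_\tau . \tag{3}$$
There are at most (2n+1)^5 types.

**Lemma 6.** An optimal marking has the following properties.

1. No clump is disjoint from Z, and no dense subgraph is disjoint from Z ∪ H.
2. Each R_i is connected, has only vertices of valence 2 and 3, and has no three consecutive bivalent vertices. Moreover, 0 ≤ 3e(R_i) − 4v(R_i) ≤ 4.
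3. s ≤ 2√n.
4. Deleting the edges of the strands from H leaves a forest.

*Proof.* Part (1) follows from the maximality of z and then of s.

By the minimality of m, no R_i contains a dense subgraph with fewer vertices. A disconnected dense graph has a dense component, and deleting a vertex of valence at most 1 preserves density. So R_i is connected and its valences are 2 or 3. Being dense, it has a trivalent vertex.

Deleting three consecutive bivalent vertices would remove three vertices and four edges, preserving density. So there are no such vertices. Deleting any one vertex lowers 3e − 4v by at most 5 and must destroy density. So 3e − 4v ≤ 4. This proves (2).

A connected dense graph with at most √n vertices is a clump. Thus v(R_i) > √n by (1), which gives (3).

In a graph with valences at most 3, edge-disjoint cycles are vertex-disjoint. So (4) follows from the maximality of t. ∎

Erase the bivalent vertices of H. The result is a trivalent graph G, the *core*, with components G_1, …, G_s. Write 2r for its number of vertices. The strands are cycles of G, of total length L.

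Each bivalent vertex of H has one half-edge of Γ that is not in H. Call this half-edge a *leg*. Let w_i be the number of legs on R_i, and put w = Σ w_i. Then m = 2r + w and 3e(H) − 4v(H) = r − w. So Lemma 6(2) gives
$$r-4s\le w\le r. \tag{4}$$

Each edge of G carries at most two legs. A connected subgraph Y of G therefore corresponds to a subgraph of H with at most v(Y) + 2e(Y) ≤ 4v(Y) vertices. That subgraph is not a clump. Applying this to each component, we get, for every subgraph Y of G,
$$v(Y)\le \sqrt n/4\quad\Longrightarrow\quad b(Y)\le 4\eta\, v(Y). \tag{5}$$
In particular, every strand has at least K vertices in G.

To *detach* a leg, separate it from its vertex, give it a new univalent end, and erase the bivalent vertex left behind. This keeps the number of vertices and lowers the number of edges by one. Detaching all legs turns Γ into the disjoint union of G and an *outside graph* W. The graph W has w new ends and contains Z.

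Call Γ *regular* if u < εn and z < εn.

**Lemma 7.** If Γ is regular, then r ≥ n/16. Moreover, some set of μ ≥ 2r/5 legs can be detached simultaneously without disconnecting Γ.

*Proof.* The subgraph induced on the vertices outside Z ∪ H has 2n−z−m vertices and at least 3n−u−3(z+m) edges. It is not dense, so n − 3u ≤ 5(z+m). Hence m ≥ 0.198n. By (4), r ≥ m/3 ≥ n/16.

Every component of W has a new end, because Γ is connected. Suppose a component has exactly one new end, has no hair, and misses Z. Its k ≥ 1 trivalent vertices span (3k−1)/2 edges. They form a clump if k = 1 and a dense subgraph if k ≥ 3. Both contradict Lemma 6(1).

So at most u+z components of W have only one new end. The number p of components of W is therefore at most (w+u+z)/2.

The legs join the components of G and W into a connected graph, and s+p−1 of them suffice for this. The number μ of remaining legs satisfies
$$\mu\ge\frac{w-u-z}{2}-s\ge\frac r2-\varepsilon n-6\sqrt n\ge\frac{2r}5 .$$
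Here we used (4), Lemma 6(3) and n ≤ 16r. ∎

Call these μ legs *mobile*, and call the other legs *frozen*.

## 6. Moving the legs

Fix a regular diagram Γ of type τ, an optimal marking, and a set of mobile legs.

A *reordering* of G is a graph G′ obtained by permuting the vertices along each strand, each vertex keeping its side branch. Its components G′_i correspond to the G_i. Fix cyclic orders at the vertices of W and of each G′.

We present H¹(G′) = H¹(G′; ℚ) as the span of oriented edges with two kinds of relations: reversal changes the sign, and the outgoing edges at any vertex sum to zero.

A *placement* assigns an oriented edge of G′ to each of the w new ends of W. Attaching the ends to these edges, in some order along each edge, gives a diagram. Call the placement *admissible* if this diagram is connected and each G′_i receives exactly w_i ends. Admissibility depends only on the component to which each end is sent.

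The diagram of an admissible placement has a marking of type τ. Indeed, Z is unchanged, the subdivided G′_i has as many vertices and edges as R_i, and t and L are unchanged. So the diagram defines an element of gr_τ. To an inadmissible placement we assign zero.

**Lemma 8.** These assignments define a linear map
$$\Phi_{G'}:H^1(G')^{\otimes w}\longrightarrow \mathrm{gr}_\tau .$$
It vanishes on every pure tensor in which three factors are the class of one oriented edge.

*Proof.* Interchange two adjacent legs on an edge of G′_i, using (C). In the error term Γ″, the subdivided G′_i loses one vertex and one edge, so it is still dense. Thus Γ″ has a marking with the same z and s and a smaller m. It is therefore zero in gr_τ. With our convention for attaching ends, the IHX relation says that the difference of the two orders is ±Γ″. Hence the order of the legs along an edge does not matter.

AS and Kirchhoff's law now give the defining relations of H¹(G′) in each factor. These relations do not move an end between components, so they respect admissibility. Thus Φ_{G′} is well defined.

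Suppose an admissible placement puts at least three legs on one edge. Deleting three consecutive bivalent vertices there leaves a smaller dense subgraph. So the diagram has type less than τ. The last assertion follows by multilinearity. ∎

Let Ω be the set of vertices of G on the strands. For a ∈ Ω, let [a] ∈ H¹(G) be the class of the side branch at a, oriented towards a.

**Lemma 9.** Let a_1, a_2, a_3 be distinct vertices on one strand. Then Φ_G vanishes on
$$\sum_{\sigma\in S_3}[a_{\sigma(1)}]\otimes[a_{\sigma(2)}]\otimes[a_{\sigma(3)}] \tag{6}$$
placed in any three factors, whatever the other factors are.

*Proof.* Let two reorderings G′ and G″ differ by an interchange along a strand edge f. Contracting f gives the same graph from both. This identifies H¹(G′) with H¹(G″), and matches the classes of corresponding edges other than f. Those classes span.

For an admissible placement avoiding f, apply (C) at f. The error term has a marking with the same z, s, m and t, and with L smaller by one. So it is zero in gr_τ. Therefore Φ_{G′} = ±Φ_{G″}, with a sign independent of the placement.

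Orient the given strand and fix one of its edges, f_0. Interchanges along its other edges realize every order of its vertices. They preserve the class of f_0 and all the classes [a].

For I ⊂ {1,2,3}, move the vertices a_i with i ∈ I directly after f_0. In this reordering,
$$y_I=f_0+\sum_{i\in I}[a_i]$$
is the class of an edge. By Lemma 8, Φ_G vanishes on y_I^{⊗3} placed in any three factors. By inclusion–exclusion, Σ_I (−1)^{3−|I|} y_I^{⊗3} equals (6). ∎

Now keep the frozen legs on their original edges. Then Φ_G restricts to a map
$$\Psi:H^1(G)^{\otimes\mu}\longrightarrow \mathrm{gr}_\tau .$$

**Proposition 10.** The rank of Ψ is at most O(1)^n n^{μ − n/1280}.

*Proof.* We construct hubs and pieces in Ω and apply Proposition 5.

**Hubs.** Every strand has at least K vertices, so t ≤ 2r/K. Divide each strand into disjoint paths with between K and 2K vertices. Their vertex sets are the hubs.

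**Pieces.** Let F be the forest obtained from G by deleting the strand edges. Its leaves are the elements of Ω, and its other vertices are trivalent. Root each tree at a leaf, so that each vertex has at most two children.

While the component of a root has at least 100 vertices, choose in it a lowest vertex with at least 50 descendants, counting itself. This vertex has at most 99 descendants, so it is not the root. Cut the edge above it. After at most 2r/50 cuts, all components have at most 100 vertices. Their nonempty intersections with Ω are the pieces.

Let B consist of the cut edges and one edge from each strand, all with chosen orientations. Then
$$|B|\le 2r/50+2r/K\le r/20 .$$

Summing vertex relations gives two facts.

- The classes [a] and the edges of B span H¹(G). Indeed, each edge of F is, up to sign, a sum of classes [a], and consecutive strand edges differ by a class [a].
- For each piece π, the sum Σ_{a∈π} [a] lies in the span of B.

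**Condition (S).** Put M = η√n, which is at least 1 for large n. Let U be a set of at most M hubs. Let Y be the union of their paths and of all components of the cut forest that meet them. Then
$$v(Y)\le 200K|U|\le\sqrt n/4 .$$

For each piece π meeting the union of U, let k_π be the size of the intersection. The chosen forest components are disjoint trees covering the vertices of Y. The paths contribute Σk_π − |U| further edges. Hence, by (5),
$$\sum_\pi(k_\pi-1)-|U|=e(Y)-v(Y)\le b(Y)\le 4\eta\cdot200K|U|=|U| .$$
Since k_π ≤ 100, we get Σ k_π(k_π−1) ≤ 200|U|. This is (S).

**The rank.** The image of Ψ is spanned by the images of words of length μ in the alphabet B ⊔ Ω. Let V_k be the span of the images of words with at least k letters from B. If k > 2|B|, some letter of B occurs three times, so V_k = 0 by Lemma 8.

For k ≤ 2|B|, fix the slots and values of k letters from B. The other j = μ−k slots give a linear map from the span of Ω^j to V_k/V_{k+1}. This map kills:

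- (R1), because the sum over a piece lies in the span of B;
- (R2), by Lemma 8;
- (R3), by Lemma 9.

So it factors through E_j. Furthermore,
$$j\ge 2r/5-r/10\ge r/4\ge\max(|\Omega|/8,\ n/64).$$
Proposition 5 therefore applies. Since μ, |B| and |Ω| are all at most 2n,
$$\operatorname{rank}\Psi\le\sum_{k\le2|B|}\binom{\mu}{k}|B|^k\Bigl(c\,|\Omega|\,(\eta\sqrt n)^{-1/10}\Bigr)^{\mu-k}\le O(1)^n\,n^{\mu-n/1280}.\qquad∎$$

## 7. Proof of Theorem 1

Fix a type τ. We bound the span in gr_τ of the diagrams of type τ in three cases. Hair colours and cyclic orders contribute only a factor O(1)^n to any count.

**Case u ≥ εn.** The Betti number is at most n+1−εn. By Lemma 3 there are at most O(1)^n n^{(1−ε)n} such diagrams.

**Case z ≥ εn.** The Betti numbers of the clumps sum to at least ηεn. By Lemma 3 there are at most O(1)^n n^{(1−ηε/2)n} such diagrams.

**Regular diagrams.** For each regular diagram choose an optimal marking and a set of mobile legs. Its *frame* consists of:

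- the connected graph obtained by detaching the mobile legs, with its hair colours and with its μ new ends distinguished from the hairs;
- the subgraph that remains of H;
- the number w_i attached to each component of that subgraph.

The graph has 2n vertices and Betti number at most n+1−μ. The decorations have O(1)^n possible values; for the numbers w_i this uses s ≤ 2√n. By Lemma 3, for each μ there are at most O(1)^n n^{n−μ} frames up to isomorphism.

For each frame choose one diagram having it, and form the map Ψ of that diagram. Any other diagram with this frame arises by reattaching the mobile ends to the distinguished subgraph, so that its i-th component has w_i legs in total. This is an admissible placement with the frozen legs on their original edges. So the class of that diagram in gr_τ lies in the image of Ψ.

By Proposition 10, the regular diagrams of type τ span a space of dimension at most
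$$\sum_{\mu\le 2n} O(1)^n\,n^{n-\mu}\cdot n^{\mu-n/1280}\le O(1)^n\,n^{(1-1/1280)n}.$$

Combining the three cases with (3) gives
$$\dim\mathcal P_n\le O(1)^n\,n^{(1-\delta_0)n},\qquad \delta_0=\eta\varepsilon/2=6.25\cdot10^{-23}.$$
After enlarging the constant, this holds for every n ≥ 1.

Finally, 𝓑_n(q) is spanned by disjoint unions of connected diagrams. Summing over the 2^{n−1} compositions of n gives
$$\dim\mathcal B_n(q)\le\sum_{n_1+\dots+n_k=n}\ \prod_i\dim\mathcal P_{n_i}\le O(1)^n\,n^{(1-\delta_0)n}.$$
Since δ < δ_0 and n! ≥ (n/e)^n, the right side is at most (n!)^{1−δ} for all large n. ∎
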